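# Log canonical singularities are perfectoid pure at almost all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the mixed characteristic analogue of the weak ordinarity conjecture, for all but finitely many primes. Log canonical singularities spread out to perfectoid pure singularities, Du Bois singularities to perfectoid injective ones, and varieties of Calabi–Yau type to perfectoid split schemes. This settles a conjecture of Yoshikawa. The plus-pure threshold of an integer polynomial equals its log canonical threshold for all large $p$. For smooth projective schemes of relative dimension $n<p$ over an unramified base, we show that a trivial canonical bundle implies perfectoid splitting, with an optimal bound, and that Fano schemes are globally $+$-regular.

## 1. Introduction

Log canonical singularities, Du Bois singularities and Calabi–Yau varieties are expected to become $F$-pure, $F$-injective and $F$-split, respectively, modulo a dense set of primes. These expectations are tied to the weak ordinarity conjecture [MS, BST] and are open. Supersingular elliptic curves show that "a dense set" cannot be replaced by "almost all".

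The mixed characteristic analogues of these notions are as follows.

* A Noetherian local ring $(R,\mathfrak m)$ of residue characteristic $p$ is *perfectoid pure* if it has a pure map to a perfectoid ring. It is *perfectoid injective* if it maps to a perfectoid ring $B$ with every $H^i_{\mathfrak m}(R)\to H^i_{\mathfrak m}(B)$ injective [BMP2].
* A scheme $X$ is *perfectoid split* if there is an affine morphism $\pi\colon Y\to X$ such that the $p$-adic completion of $Y$ is perfectoid and $\mathcal O_X\to\pi_*\mathcal O_Y$ is *ind-split*, that is, a filtered colimit of split maps [IY].
* A normal scheme $X$ is *globally $+$-regular* if $\mathcal O_X\to g_*\mathcal O_{X'}$ splits for every finite surjection $g\colon X'\to X$ [BMP1].

### Previous results

Yoshikawa conjectured that a smooth proper family of Calabi–Yau varieties over a base smooth over $\mathbb Z$ is perfectoid split at a dense set of closed points [Y2, Conjecture 1.2]. He proved this for hypersurfaces: over an unramified base, a smooth Calabi–Yau hypersurface of dimension $n$ and degree $d$ is perfectoid split if $p>n$ and $p\nmid d$. He also proved that smooth Fano hypersurfaces are globally $+$-regular if $p\ge n$ and $p\nmid d$.

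Perfectoid splitting is also known for lifts of elliptic curves and canonical lifts of ordinary abelian varieties [IY]. There are further results on del Pezzo surfaces [On], on the weaker lim-perfectoid splitting of certain surfaces [BD], and on quasi-$F$-splitting of Fano threefolds [FT].

Locally, complete intersections with $F$-pure or quasi-$F$-split reduction are perfectoid pure [BMP2, Y1]. Klt singularities can be treated for large $p$ through $F$-regularity and adjunction [MSTWW]. In the opposite direction, perfectoid injective singularities are Du Bois after inverting $p$, and normal $\mathbb Q$-Gorenstein perfectoid pure singularities are log canonical after inverting $p$ [BMP2, Theorem C].

### New results

Let $\overline{\mathbb Z}$ be the ring of algebraic integers. Call a $\overline{\mathbb Z}$-scheme $Y$ *everywhere perfectoid* if it is flat over $\mathbb Z$ and, for every prime $p$, the $p$-th power map $\mathcal O_Y/p^{1/p}\to\mathcal O_Y/p$ is bijective. This property is preserved by localization. It implies that every $p$-adic completion of $Y$ is perfectoid [BMS, Lemma 3.10].

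**Theorem A.** *Let $X$ be an integral scheme, flat over $\mathbb Z$ and proper over an affine scheme $S$ of finite type over $\mathbb Z$. Suppose that $(X_{\mathbb Q},\Delta)$ is log canonical and $K_{X_{\mathbb Q}}+\Delta\sim_{\mathbb Q}0$ for some $\mathbb Q$-divisor $\Delta\geq 0$. Assume either that $X\to S$ is projective, or that $X_{\mathbb Q}$ is smooth and $\Delta=0$.*

*Then there are $N\geq1$ and an integral morphism $\pi\colon Y\to X[1/N]$, with $Y$ everywhere perfectoid, such that $\mathcal O\to\pi_*\mathcal O_Y$ is ind-split. In particular, $X\times_S\operatorname{Spec}\mathcal O_{S,s}$ is perfectoid split for every point $s$ of residue characteristic $p\nmid N$.*

Thus a single cover works for all large primes at once.

**Corollary (Yoshikawa's conjecture).** *Let $S$ be smooth of finite type over $\mathbb Z$. Let $X\to S$ be smooth and proper, with geometrically connected fibres having trivial canonical bundle. Then $X\times_S\operatorname{Spec}\mathcal O_{S,s}$ is perfectoid split for every $s$ of sufficiently large residue characteristic.*

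Indeed, by Grauert's theorem $S$ is covered by finitely many connected affine opens over which $\omega_{X/\mathbb Z}$ is trivial, and Theorem A applies to each.

**Theorem B.** *Let $R$ be a finitely generated $\mathbb Z$-algebra.*

1. *If $(\operatorname{Spec}R_{\mathbb Q},\Delta)$ is log canonical for some $\mathbb Q$-divisor $\Delta\ge0$, then $R_{\mathfrak p}$ is perfectoid pure for all $\mathfrak p$ of sufficiently large residue characteristic. The converse holds if $R_{\mathbb Q}$ is normal and $\mathbb Q$-Gorenstein.*
2. *$R_{\mathbb Q}$ is Du Bois if and only if $R_{\mathfrak p}$ is perfectoid injective for all $\mathfrak p$ of sufficiently large residue characteristic.*

The new implications are those starting from characteristic zero. Their converses come from [BMP2].

**Theorem C.** *Let $V$ be a mixed characteristic discrete valuation ring with maximal ideal $(p)$. Let $X$ be smooth and projective over $V$, of relative dimension $n$ with $1\le n<p$.*

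1. *If $\omega_{X/V}$ is trivial, then $X$ is perfectoid split.*
2. *If $\omega_{X/V}^{-1}$ is ample, then $X$ is globally $+$-regular.*

*Statement (1) fails for every pair $(n,p)$ with $n\ge p$.*

We do not claim that the bound in (2) is optimal. For Fano hypersurfaces, [Y2] also reaches some smaller primes.

The *plus-pure threshold* of $f\in R=\mathbb Z_p[[x_1,\dots,x_n]]$ is the supremum of the rational $t\geq 0$ for which $R\to R^+$, $1\mapsto f^t$, is pure; see [CPQST]. Here $R^+$ is the absolute integral closure.

**Theorem D.** *Let $0\ne f\in\mathbb Z[x_1,\dots,x_n]$ with $f(0)=0$. For all sufficiently large $p$, the plus-pure threshold of $f$ in $\mathbb Z_p[[x_1,\dots,x_n]]$ equals $\operatorname{lct}_0(f)$.*

### Method

We must show that certain coherent cohomology classes survive on a perfectoid cover. There are two ingredients.

The first is archimedean (§2). The integral closure of a ring in the continuous complex functions on a compact space is everywhere perfectoid. This produces covers that kill only Betti classes supported on a prescribed divisor.

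The second is $p$-adic (§§3–4). When $p$ is large compared with the dimension, coherent cohomology modulo $p^m$ injects into étale cohomology tensored with $\mathcal O_{\mathbb C_p}$. It still injects after dividing by Gysin images from smooth divisors.

**Conventions.** We spread objects over $\mathbb Q$ out over $\mathbb Z[1/N]$. To *enlarge $N$* is to replace it by a multiple. In cohomology groups, $\mathcal F/p^m$ means $\mathcal F\otimes^L\mathbb Z/p^m$. For a scheme $Z$ over $S$ and a closed point $s\in S$, we write $H^i_s(Z,\mathcal F)$ for cohomology with supports in the fibre over $s$.

## 2. Perfectoid covers from compact sets

Let $Z$ be separated and of finite type over a Noetherian subring $\Lambda\subset\mathbb C$.

**Lemma 2.1.** *Let $\mathcal K$ be a compact space and $a\colon\mathcal K\to Z(\mathbb C)$ a continuous map. Suppose $Z$ is covered by affine opens $Z_\alpha$ such that each $Z_\alpha(\mathbb C)$ contains $a(\mathcal K)$. Then there is an everywhere perfectoid scheme $Y=\varprojlim Z'$, a cofiltered limit of finite $Z$-schemes, such that $a$ lifts continuously to every $Z'(\mathbb C)$.*

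*Proof.* Let $\mathcal C$ be the ring of continuous functions $\mathcal K\to\mathbb C$. Pulling back functions from any $Z_\alpha$ defines an affine morphism $\operatorname{Spec}\mathcal C\to Z$, independent of $\alpha$. Let $\pi\colon Y\to Z$ be the normalization of $Z$ in this morphism. Over $Z_\alpha$, it is the spectrum of the integral closure $B$ of $\mathcal O(Z_\alpha)$ in $\mathcal C$. This is a torsion-free $\overline{\mathbb Z}$-algebra.

Fix a prime $p$ and $b\in B$. If $b^p\in pB$, then $b/p^{1/p}\in\mathcal C$ is integral over $B$, so lies in $B$. Thus $B/p^{1/p}\to B/p$ is injective.

For a large integer $M$, the function $b+pM$ takes values in the right half-plane. It therefore has a continuous $p$-th root, which again lies in $B$. Thus $B/p^{1/p}\to B/p$ is surjective.

Finally, $\pi_*\mathcal O_Y$ is the filtered union of its coherent subalgebras. Let the $Z'$ be their spectra. The inclusions into $\mathcal C$ give the lifts of $a$. ∎

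**Proposition 2.2.** *Let $U\subset Z_{\mathbb C}$ be one of the following:*

* *(i) the open set $\{x_0\neq0\}$, for a closed embedding $Z\subset\mathbb P^r_\Lambda$;*
* *(ii) the intersection $\bigcap_\alpha Z_{\alpha,\mathbb C}$, for a finite affine open cover of $Z$.*

*Then there is an everywhere perfectoid limit $Y=\varprojlim Z'$ of finite $Z$-schemes with the following property. For any constant coefficients, a class in $H^*(Z(\mathbb C))$ that vanishes on some $Z'(\mathbb C)$ also vanishes on $U(\mathbb C)$.*

*Proof.* Choose a finite CW complex $\mathcal K$ and a homotopy equivalence $\mathcal K\to U(\mathbb C)$. It suffices to check the hypothesis of Lemma 2.1. In case (ii) it is clear. In case (i) the functions $x_j/x_0$ are bounded on $\mathcal K$. So we may use the affine opens $\{x_0\ne0\}$ and $\{x_j+Mx_0\neq0\}$ for $1\le j\le r$, where $M$ is a large integer. ∎

## 3. Injectivity of the period map

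Let $k$ be a countable algebraically closed field of characteristic $p$, and put $W=W(k)$. Let $C$ be a completed algebraic closure of $W[1/p]$. Fix an abstract isomorphism $C\cong\mathbb C$, and use it to identify étale cohomology with finite coefficients with singular cohomology. Dimensions of $W$-schemes are relative dimensions.

### 3.1. The period map

For a $\mathbb Z_p$-module $T$ of finite length, put
$$T^\natural=\operatorname{Hom}_{\mathcal O_C}(\mathfrak m_C,\,T\otimes\mathcal O_C).$$
This functor is left exact, and $T\otimes\mathcal O_C\to T^\natural$ is injective.

Let $X$ be any proper $W$-scheme. The primitive comparison theorem [Sch, Theorems 3.13 and 3.17], which allows singularities, says that
$$R\Gamma(X_C,\mathbb Z/p^m)\otimes\mathcal O_C\longrightarrow R\Gamma_{\text{ét}}(X_C^{\rm ad},\mathcal O^+/p^m)$$
is an almost quasi-isomorphism. The functor $\operatorname{Hom}(\mathfrak m_C,-)$ inverts almost isomorphisms. Pullback of functions therefore gives a natural map
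$$\operatorname{per}\colon H^i(X,\mathcal O/p^m)\longrightarrow H^i(X_C,\mathbb Z/p^m)^\natural .$$

All our cohomology theories and comparison maps are functorial in derived $\infty$-categories. By taking finite limits, they extend to finite semi-simplicial schemes and to relative cohomology. We call such configurations *diagrams*. The period map commutes with the resulting boundary maps.

### 3.2. Prismatic input

Let $\mathfrak S=W[[u]]$, with $\varphi(u)=u^p$, and put $E=u-p$. The map $\mathfrak S\to A_{\inf}=W(\mathcal O_C^\flat)$, $u\mapsto[p^\flat]$, is faithfully flat, and $A_{\inf}/E=\mathcal O_C$.

For $X$ smooth and proper over $W$ of dimension at most $n$, let $\mathcal D=\mathcal D(X)$ be its prismatic cohomology over $(\mathfrak S,E)$. It is a perfect complex with a cup product and a linearized Frobenius $\Phi\colon\varphi^*\mathcal D\to\mathcal D$. Write $\mathcal D_m=\mathcal D/p^m$. Let $\mathrm{HT}_X$ be the Hodge–Tate complex of sheaves, so that $\mathcal D/E=R\Gamma(X,\mathrm{HT}_X)$. We use the following known facts, all natural in $X$.

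**(P1) Hodge–Tate comparison and Sen operator** ([BS, Theorem 1.8], [BL, §§3.5, 4.5, 4.7]). We have $\mathcal H^j(\mathrm{HT}_X)\cong\Omega^j_{X/W}$. In particular there is a map $\kappa\colon R\Gamma(X,\mathcal O)\to\mathcal D/E$. The complex $\mathcal D/E$ has an endomorphism $\Theta$ which is a derivation for the cup product. It preserves the filtration with graded pieces $R\Gamma(X,\Omega^j)[-j]$, and acts on the $j$-th piece by $-j$.

**(P2) Frobenius** ([BS, §15]). The map $\Phi$ carries the Nygaard filtration to the $E$-adic filtration, inducing $\tau^{\le j}\mathrm{HT}_X\to\mathrm{HT}_X$ on graded pieces. So the cone of $\Phi$ has a finite filtration with graded pieces $R\Gamma(X,\tau^{>j}\mathrm{HT}_X)$ for $0\le j<n$. Moreover $(\varphi^*\mathcal D)/E\cong R\Gamma_{\rm dR}(X/W)$, and $\Phi$ modulo $E$ is the projection to $R\Gamma(X,\mathcal O)$ followed by $\kappa$.

**(P3) Étale comparison** ([BS, Theorems 1.8 and 17.2], [BMS, Theorems 5.7 and 14.3]). Put $T=H^i(X_C,\mathbb Z/p^m)$. Evaluation on perfect prisms maps $H^i(\mathcal D_m)$ to $H^i_{\text{proét}}(X_C^{\rm ad},\mathbb A_{\inf}/p^m)$, which is almost isomorphic to $T\otimes A_{\inf}$. Passing to almost elements gives a $\varphi$-equivariant, multiplicative map
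$$\iota\colon H^i(\mathcal D_m)\to T\otimes A_{\inf}.$$
It induces an isomorphism $H^i(\mathcal D_m)\otimes_{\mathfrak S}W(C^\flat)\cong T\otimes W(C^\flat)$. By construction, if $x$ reduces modulo $E$ to $\kappa(\eta)$, then $\iota(x)$ reduces modulo $E$ to $\operatorname{per}(\eta)$.

We record three consequences.

**(3.1)** *For a diagram of dimension at most $n<p$, the map $\kappa\colon H^i(\mathcal O/p^m)\to H^i(\mathcal D_m/E)$ is injective.* Indeed, $\prod_{j=1}^n(\Theta+j)$ kills the cohomology of the cone of $\kappa$, and acts on the source by the unit $n!$.

**(3.2)** *For a diagram of dimension at most $n$, the kernel and cokernel of $\Phi$ on $H^i(\mathcal D_m)$ are killed by $E^n$.* Indeed, each of the $n$ graded pieces in (P2) is a complex of $\mathfrak S/E$-modules.

**(3.3)** *For a single scheme, this kernel is killed by $E^{\max(i-1,0)}$ and this cokernel by $E^i$.* Indeed, the sheaves $\Omega^a$ have no $p$-torsion, so the $j$-th graded piece modulo $p^m$ lies in degrees $>j$. Hence $E^a$ kills the $a$-th cohomology of the cone, for each $a\ge0$.

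### 3.3. Frobenius modules

A *$\varphi$-module* is a finitely generated $\mathfrak S$-module $M$, killed by a power of $p$, with a linear map $\Phi\colon\varphi^*M\to M$. We write $\varphi$ for the associated semilinear map. We say $M$ has *height $\le r$* if $E^r$ kills $\operatorname{coker}\Phi$. On such modules, inverting $u$ is the same as inverting $E$.

The length argument in the next lemma goes back to Raynaud and Fontaine–Laffaille. See [LL] for its use in prismatic cohomology.

**Lemma 3.1.** *(a) If $E^{p-2}$ kills the kernel of $\Phi$ on a $\varphi$-module $M$, then $M$ has no $u$-torsion and $\Phi$ is injective.*

*Now let $M\subset M'$ be $\varphi$-modules without $u$-torsion, with $M[1/u]=M'[1/u]$.*

*(b) If $M$ has height $\le p-2$, then $M=M'$.*

*(c) If $pM=0$ and $M$ has height $\le p-1$, then $\Phi(\varphi^*M)\cap uM'\subset uM$.*

*Proof.* Recall that $\varphi\colon\mathfrak S\to\mathfrak S$ is flat.

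(a) Let $Q\subset M$ consist of the elements killed by $p$ and by a power of $u$. Suppose $Q\neq0$, and let $(u^a)$ be its annihilator in $k[[u]]$. Then $\varphi^*Q$ has annihilator $(u^{pa})$, while $u^a\varphi^*Q\subset\ker\Phi$. So $pa\le a+p-2$, which is impossible for $a\ge1$. Thus $M$ and $\varphi^*M$ have no $u$-torsion, and $\ker\Phi=0$.

In (b) and (c), $\Phi[1/u]$ is surjective, hence bijective by counting lengths. So $\Phi$ is injective on $\varphi^*M'$. Put $Q=M'/M$.

(b) By the snake lemma, the kernel of $\Phi$ on $Q$ embeds in its cokernel on $M$. By (a), the $u$-power torsion module $Q$ is zero.

(c) Put $I=\Phi(\varphi^*M)$, so that $u^{p-1}M\subset I$. The map $\varphi$ sends a $k[[u]]$-basis of $M$ to a basis of $I$. Hence, if $z\in M'$ has annihilator $(u^a)$ modulo $M$, then $\varphi(z)$ has annihilator $(u^{pa})$ modulo $I$. For $a$ maximal we have $u^a\varphi(z)\in M$, so $pa\le a+p-1$. Therefore $uQ=0$, and
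$$u^{p-1}\varphi(z)\notin I\qquad\text{for all }z\in M'\setminus M.\tag{$*$}$$
In particular $\varphi(z)\notin M$ for such $z$. So $\varphi$ is injective, hence bijective, on the finite-dimensional $k$-vector space $Q$.

Suppose $uz\in I$ with $z\in M'\setminus M$. Write $z=\varphi(z')+y$ with $z'\in M'\setminus M$ and $y\in M$. Then $u^{p-1}\varphi(z')=u^{p-2}(uz)-u^{p-1}y\in I$, contradicting $(*)$. ∎

Suppose $M$ is a $\varphi$-module without $u$-torsion, and $\iota\colon M\to T\otimes A_{\inf}$ is equivariant and becomes an isomorphism over $W(C^\flat)$. Put
$$M^+=M[1/u]\cap(T\otimes A_{\inf}).$$
For some $c$ we have $T\otimes A_{\inf}\subset u^{-c}M\otimes_{\mathfrak S} A_{\inf}$. Faithful flatness gives $M^+\subset u^{-c}M$, so $M^+$ is a $\varphi$-module. For $x\in M$,
$$\iota(x)\equiv0\pmod E\iff x\in EM^+.\tag{3.4}$$

### 3.4. Injectivity

**Proposition 3.2.** *For a diagram of smooth proper $W$-schemes of dimension at most $p-2$, the map $\operatorname{per}$ is injective for all $i$ and $m$.*

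*Proof.* By (3.2) and Lemma 3.1(a), no $H^j(\mathcal D_m)$ has $E$-torsion. So $H^i(\mathcal D_m/E)=M/EM$, where $M=H^i(\mathcal D_m)$. Lemma 3.1(b) gives $M=M^+$. By (3.4), the map $M/EM\to T\otimes\mathcal O_C$ is injective. Now use (3.1) and (P3). ∎

The next statement includes the boundary case $n=p-1$. It is needed only for Theorem C.

**Proposition 3.3.** *Let $X\subset\mathbb P^r_W$ be smooth, closed and of pure dimension $n$, with $1\le n<p$. Let $h$ be the hyperplane class, and put*
$$\overline T=H^n(X_C,\mathbb Z/p^m)\big/h\,H^{n-2}(X_C,\mathbb Z/p^m).$$
*Let $\eta\neq0$ lie in the image of $p^{m-1}\colon H^n(X,\mathcal O/p)\to H^n(X,\mathcal O/p^m)$. Then $\operatorname{per}(\eta)$ is nonzero in $\overline T^\natural$.*

*Proof.* **Step 1: lifting the class.** Let $t_i$ be the number of cyclic torsion summands of the $k[[u]]$-module $H^i(\mathcal D_1)$. By (3.3) and Lemma 3.1(a), $t_i=0$ for $i\le n$. By (P2) and (P3),
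$$\dim H^i_{\rm dR}(X_k)=\dim H^i(X_C,\mathbb F_p)+t_i+t_{i+1}.$$
Compare $i=n-1$ with $i=n+1$, using Poincaré duality in both theories. This gives $t_{n+1}=0$. Thus $\varphi^*H^n(\mathcal D_1)\to H^n_{\rm dR}(X_k)$ is onto.

The map $H^n_{\rm dR}(X_k)\to H^n(X_k,\mathcal O)$ is also onto, since the Hodge spectral sequence degenerates [DI]. Choose a preimage $\eta_1\in H^n(X_k,\mathcal O)$ of $\eta$. By (P2), there is $x\in\Phi(\varphi^*H^n(\mathcal D_1))$ reducing to $\kappa(\eta_1)$.

**Step 2: dividing by the hyperplane class.** Let $\tilde h$ be the pullback of a generator of $H^2(\mathcal D(\mathbb P^r))=\mathfrak S\{-1\}$. Then $\varphi(\tilde h)$ is a unit multiple of $E\tilde h$, and $\Theta\tilde h=-\tilde h$ modulo $E$. Put
$$\overline M=H^n(\mathcal D_m)\big/\tilde h\,H^{n-2}(\mathcal D_m).$$
By (3.3), the submodule $\tilde hH^{n-2}(\mathcal D_m)$ has height $\le n-1\le p-2$. By (3.3) and Lemma 3.1(a), $\Phi$ is injective for $H^n(\mathcal D_m)$. The snake lemma and Lemma 3.1(a) now show that $\overline M$ has no $u$-torsion. By (P3), we have a map $\iota\colon\overline M\to\overline T\otimes A_{\inf}$ that becomes an isomorphism over $W(C^\flat)$.

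Let $y\in\overline M$ be the image of $x$ under $p^{m-1}\colon\mathcal D_1\to\mathcal D_m$. The operator $\prod_{j=1}^{n-1}(\Theta+j)$ kills $\tilde hH^{n-2}(\mathcal D_m/E)$. It multiplies the nonzero class $\kappa(\eta)$ by the unit $(n-1)!$. Hence $y\notin E\overline M$.

**Step 3: conclusion.** Let $M\subset\overline M$ be the image of $H^n(\mathcal D_1)$. It is killed by $p$ and has height $\le n\le p-1$, and $y\in\Phi(\varphi^*M)\setminus uM$. Apply Lemma 3.1(c) with $M'=M[1/u]\cap\overline M^+$. It gives $y\notin E\overline M^+$, and (3.4) finishes the proof. ∎

## 4. Coherent classes survive on a perfectoid cover

### 4.1. Gysin images

A *smooth divisor* $D_\bullet$ in a smooth semi-simplicial scheme $X_\bullet$ consists of smooth relative divisors $D_j\subset X_j$, possibly empty, such that every face map pulls $D_{j-1}$ back to $D_j$. Its *Gysin image* is the image of $H^i_{D_\bullet}(X_\bullet)\to H^i(X_\bullet)$ on complex points. Equivalently, it is the kernel of restriction to $X_\bullet\setminus D_\bullet$.

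**Lemma 4.1.** *Let $X_\bullet$ be a finite semi-simplicial scheme whose terms are smooth and proper over $W$ of dimension at most $p-3$. Let $\mathrm{Gy}\subset T=H^i(X_{\bullet,C},\mathbb Z/p^m)$ be the sum of the Gysin images of finitely many smooth divisors $D^1_\bullet,D^2_\bullet,\dots$. Then $H^i(X_\bullet,\mathcal O/p^m)\to(T/\mathrm{Gy})^\natural$ is injective.*

*Proof.* Start with $X_\bullet\times\mathbb P^1$ and its sections $\sigma_0,\sigma_1$ at $0$ and $1$. Blow up $\sigma_0(D^1_\bullet)$, and replace $\sigma_0$ by its strict transform, which is again a section. Then blow up $\sigma_0(D^2_\bullet)$, and so on. The centres are smooth and compatible with pullback by face maps. We obtain a smooth proper $\mathcal X_\bullet\to X_\bullet$ of dimension at most $p-2$, with two disjoint sections.

In either cohomology theory, consider the boundary map
$$\delta\colon H^i(X_\bullet)\to H^{i+1}(\mathcal X_\bullet,\sigma_0\sqcup\sigma_1),\qquad\alpha\mapsto\partial(\alpha,0).$$

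In coherent cohomology, $R\Gamma(\mathcal X_\bullet,\mathcal O)=R\Gamma(X_\bullet,\mathcal O)$. So restriction to the two sections has diagonal image, and $\delta$ is injective.

In Betti cohomology, $\delta$ kills $\mathrm{Gy}$. To see this, let $F_\bullet$ be the exceptional divisor at the stage where $\sigma_0(D^a_\bullet)$ is blown up. It is a $\mathbb P^1$-bundle over $D^a_\bullet$. It misses $\sigma_1$, and it meets $\sigma_0$ transversally in a section of this bundle. By the Thom isomorphism, a class $\alpha$ in the Gysin image of $D_\bullet^a$ comes from some $\beta\in H^{i-2}(D^a_\bullet)$. Pull $\beta$ back to $F_\bullet$, apply the Gysin map, and pull back to $\mathcal X_\bullet$. The resulting class restricts to $(\alpha,0)$ on the two sections. So $\delta(\alpha)=0$.

If $\operatorname{per}(\eta)$ vanishes in $(T/\mathrm{Gy})^\natural$, it follows that $\operatorname{per}(\delta\eta)=0$. Proposition 3.2 gives $\delta\eta=0$, and hence $\eta=0$. ∎

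### 4.2. Global classes

For schemes over $\mathbb Z[1/N]$ and $p\nmid N$, we apply §3 with $k=\overline{\mathbb F}_p$.

**Proposition 4.2.** *Let $Z$ be proper over $\mathbb Z[1/N]$. Let $X_\bullet\to Z$ be a finite semi-simplicial scheme with smooth projective terms. Assume one of the following:*

* *(a) $Z$ is projective;*
* *(b) $X_\bullet$ is a single scheme $X_0$, and $Z$ is covered by affine opens with dense preimages in $X_0$.*

*After enlarging $N$, there is an integral morphism $Y\to Z$, with $Y$ everywhere perfectoid, having the following property. For all $p\nmid N$ and all $i,m$, a class in $H^i(Z_W,\mathcal O/p^m)$ that vanishes on $Y_W$ also vanishes on $X_{\bullet,W}$.*

*Proof.* We first choose $U$ as in Proposition 2.2, and smooth divisors on $X_\bullet$, so that for all $p\nmid N$:

(†) classes in $H^i(Z(\mathbb C),\mathbb Z/p^m)$ that vanish on $U$ pull back into $\mathrm{Gy}$.

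In case (a), choose by Bertini a hyperplane over $\mathbb Q$ whose pullback to each $X_{j,\mathbb Q}$ is a smooth divisor. After enlarging $N$, it is a coordinate hyperplane and defines a smooth divisor on $X_\bullet$. Let $U$ be its complement. Then (†) is immediate.

In case (b), let $U$ be the intersection of a finite cover by the given opens. Blow up $X_0$ along smooth centres and enlarge $N$, so that the complement of the preimage $U_0$ of $U$ is a simple normal crossing divisor with smooth components $D^a$. This does not change $R\Gamma(X_0,\mathcal O)$. By [De, Corollaire 8.2.8], the sequence of Betti groups
$$\textstyle\bigoplus_aH^{i-2}(D^a)\to H^i(X_0)\to H^i(U_0)$$
is exact with rational coefficients. The integral groups are finitely generated. Enlarge $N$ so that, over $\mathbb Z[1/N]$ and for all $i$, the sequence is exact and its terms and cokernels are free. It is then exact with coefficients in $\mathbb Z/p^m$ for $p\nmid N$. This gives (†).

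Enlarge $N$ so that Lemma 4.1 applies, and take $Y=\varprojlim Z'$ from Proposition 2.2. Suppose $\eta$ vanishes on $Y_W$. Then it vanishes on some $Z'_W$. By naturality and left exactness,
$$\operatorname{per}(\eta)\in\ker\big(H^i(Z_C,\mathbb Z/p^m)\to H^i(Z'_C,\mathbb Z/p^m)\big)^\natural .$$
Classes in this kernel vanish on $U$. By (†), the pullback of $\operatorname{per}(\eta)$ to $X_\bullet$ lies in $\mathrm{Gy}^\natural$. By Lemma 4.1, $\eta$ vanishes on $X_{\bullet,W}$. ∎

### 4.3. Classes with supports

We pass to local statements by duality and a cyclic cover, following the strategy used in characteristic $p$ in [MS, BST]. The *socle* of a module supported at a closed point is the submodule killed by the maximal ideal.

**Lemma 4.3.** *Let $P=\mathbb P^r_{\mathbb Z[1/N]}$ and $G\in D^b_{\rm coh}(P)$. After enlarging $N$, there is an ample line bundle $L$ with the following property. For all $p\nmid N$, all $s\in P(k)$ and all $i,m$, the map*
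$$H^i_s(P_W,G\otimes L^{-1}/p^m)\to H^i(P_W,G\otimes L^{-1}/p^m)$$
*is injective on the socle.*

*Proof.* Let $\mathcal H^j$ be the cohomology sheaves of $R\mathcal Hom(G,\omega_{P}[r])$. Enlarge $N$ so that they are flat over $\mathbb Z[1/N]$. Their formation then commutes with base change. Choose $L$ so that all $\mathcal H^j\otimes L$ are globally generated and have no higher cohomology. These properties persist over $W/p^m$.

Put $\mathcal F=(\mathcal H^{-i}\otimes L)_{W/p^m}$. By Serre duality and local duality over the self-injective ring $W/p^m$, our map is dual to $H^0(\mathcal F)\to\widehat{\mathcal F}_s$. Its restriction to the socle is dual to $H^0(\mathcal F)\to\mathcal F\otimes k(s)$. This is onto, because $\mathcal F$ is globally generated and $k(s)=k$. ∎

**Theorem 4.4.** *Let $Z^\sharp\to Z\to S$ be proper morphisms of schemes of finite type over $\mathbb Z$, with $S$ affine. Assume one of the following:*

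* *(a) both morphisms are projective and $Z^\sharp_{\mathbb Q}$ is Du Bois;*
* *(b) $Z^\sharp=Z$, and $Z_{\mathbb Q}$ is smooth and irreducible.*

*Then there are $N$ and an integral morphism $Y\to Z[1/N]$, with $Y$ everywhere perfectoid, such that for all closed points $s\in S[1/N]$ and all $i$,*
$$\ker\big(H^i_s(Z,\mathcal O)\to H^i_s(Y,\mathcal O)\big)\subset\ker\big(H^i_s(Z,\mathcal O)\to H^i_s(Z^\sharp,\mathcal O)\big).$$

*Proof.* **Construction.** We may take $S=\mathbb A^r\subset P=\mathbb P^r$. Over $\mathbb Q$, choose compactifications $\overline Z^\sharp\to\overline Z\to P$ that restrict to the given maps over $S$.

In case (a), take them projective, and let $X_\bullet\to\overline Z^\sharp$ be a finite semi-simplicial hyperresolution with smooth projective terms [GNPP]. In case (b), take $\overline Z^\sharp=\overline Z$ integral. Let $X_\bullet=X_0$ be a projective resolution of it, which exists by Chow's lemma and Hironaka's theorem.

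Let $G$ be the derived direct image of $\mathcal O_{X_\bullet}$ on $P$. Over $S$, it equals the derived direct image of $\mathcal O_{Z^\sharp}$. In case (a) this is the definition of Du Bois singularities, and in case (b) it follows from smoothness. Spread everything out, including this isomorphism.

Choose $L$ as in Lemma 4.3. Let $\widetilde P=\operatorname{Spec}(\mathcal O\oplus L^{-1})$ be the double cover of $P$ branched along a general member of $|L^2|$. Let $\widetilde Z$ and $\widetilde X_\bullet$ be the base changes of $\overline Z$ and $X_\bullet$. By Bertini, $\widetilde X_\bullet$ has smooth terms after enlarging $N$.

Proposition 4.2 applies to $\widetilde X_\bullet\to\widetilde Z$; in case (b), use preimages of nonempty affine opens of $\overline Z$. It gives $\overline Y\to\widetilde Z$. Let $Y$ be the part of $\overline Y$ over $S$.

**Verification.** Let $s$ have residue characteristic $p\nmid N$. The map $\mathbb Z_{(p)}\to W$ is faithfully flat, and
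$$H^{i+1}_s(-,\mathcal O)\otimes W=\bigoplus_{s'}\varinjlim_mH^i_{s'}((-)_W,\mathcal O/p^m),$$
where $s'$ runs over the points of $S(k)$ above $s$. So it suffices to prove the inclusion for the groups $H^i_{s'}((-)_W,\mathcal O/p^m)$.

Suppose $\xi\in H^i_{s'}(Z_W,\mathcal O/p^m)$ vanishes on $Y_W$ but has nonzero image in $H^i_{s'}(P_W,G/p^m)$. After multiplying $\xi$ by a function on $S_W$, we may assume this image is a nonzero socle element. Trivialize $L$ near $s'$ and forget supports. We obtain
$$\eta\in H^i(\overline Z_W,L^{-1}/p^m)\subset H^i(\widetilde Z_W,\mathcal O/p^m).$$

By Lemma 4.3, $\eta$ has nonzero image in the direct summand $H^i(X_{\bullet,W},L^{-1}/p^m)$ of $H^i(\widetilde X_{\bullet,W},\mathcal O/p^m)$. On the other hand, $\eta$ vanishes in $H^i(\overline Y_W,L^{-1}/p^m)$, since $\xi$ vanishes on $Y_W$. The map $L^{-1}\to\mathcal O_{\widetilde Z}\to\mathcal O_{\overline Y}$ factors through $L^{-1}\otimes\mathcal O_{\overline Y}$. So $\eta$ vanishes in $H^i(\overline Y_W,\mathcal O/p^m)$. This contradicts Proposition 4.2. ∎

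## 5. Proofs of Theorems A and B

### Proof of Theorem A

**Step 1: a factorization in characteristic zero.** In this step we work over $\mathbb Q$ and write $X$ for $X_{\mathbb Q}$. Let $n=\dim X$. Choose a rational $n$-form $\omega_0$ with divisor $K_X$, and a rational function $\psi$ with $\operatorname{div}\psi=r(K_X+\Delta)$ for some $r\geq1$.

Let $\nu\colon X'\to X$ be the normalization in the field generated by a root $\psi^{1/r}$, and put $\theta=\psi^{-1/r}\nu^*\omega_0$. Let $\Sigma\subset X'$ be the reduced preimage of the non-klt locus of $(X,\Delta)$. Choose a projective resolution $X_0\to X'$ on which the reduced preimage $F$ of $\Sigma$ is a simple normal crossing divisor. Write $\rho\colon X_0\to X$ for the composite.

On $X_0$ we have $\operatorname{div}\theta=K_{X_0}-\rho^*(K_X+\Delta)$. The conditions "discrepancies $\ge-1$" and "discrepancies $>-1$" are preserved by finite crepant pullback [KM, Proposition 5.20]. Since $\operatorname{div}\theta$ has integer coefficients, it follows that
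$$\theta\in H^0(X_0,\omega_{X_0}(F)).$$

For a local section $\alpha$ of $\omega_X$, the function $\nu^*\alpha/\theta$ has divisor $\nu^*(\operatorname{div}\alpha+\Delta)\ge0$, so it is regular. Let $\mathcal J\subset\omega_X$ be the subsheaf of those $\alpha$ for which this function vanishes on $\Sigma$. The divisorial part of the non-klt locus is $\lfloor\Delta\rfloor$. Hence $\mathcal J=\omega_X$ in codimension one.

By Grauert–Riemenschneider vanishing, we have maps
$$\mathcal J\to\nu_*\mathcal I_\Sigma\to R\rho_*\mathcal O_{X_0}(-F)\xrightarrow{\ \theta\ }R\rho_*\omega_{X_0}=\rho_*\omega_{X_0}\xrightarrow{\operatorname{tr}/\deg\nu}\omega_X.$$
Their composite is the inclusion, as one checks at the generic point.

In the projective case, form the doubles
$$Z=X'\sqcup_\Sigma X',\qquad Z^\sharp=X_0\sqcup_FX_0.$$
Their structure sheaves decompose compatibly as $\mathcal O_{X'}\oplus\mathcal I_\Sigma$ and $\mathcal O_{X_0}\oplus\mathcal O_{X_0}(-F)$. Since $X_0$ and $F$ are Du Bois, so is $Z^\sharp$, by the Mayer–Vietoris triangle for the Du Bois complex.

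In the smooth case with $\Delta=0$, the map $\nu$ is étale and $\Sigma$ is empty. We then take $Z=Z^\sharp=X_0=X'$.

In both cases $Z$ is finite over $X$. Omitting derived direct images to $X$, the inclusion of $\mathcal J$ factors as
$$\mathcal J\to\mathcal O_Z\to\mathcal O_{Z^\sharp}\to\omega_X.\tag{5.1}$$

**Step 2: splitting.** Spread out over $\mathbb Z[1/N]$, and now write $X$ for $X[1/N]$. We may assume that $X$ is normal, that (5.1) holds, and that $\mathcal J=\omega_X$ in codimension one. Take $Y\to Z$ from Theorem 4.4, and let $\pi\colon Y\to X$ be the composite.

Let $s\in S[1/N]$ be a closed point. For coherent $\mathcal G$ on $X$, Grothendieck duality and local duality give
$$H^{n+1}_s(X,\mathcal G)^\vee\cong\operatorname{Hom}_X(\mathcal G,\omega_X)^\wedge_s,\tag{5.2}$$
where $\vee$ denotes the Matlis dual. Since $\mathcal Hom(\mathcal J,\omega_X)=\mathcal O_X$, the map $H^{n+1}_s(\mathcal J)\to H^{n+1}_s(\omega_X)$ is an isomorphism. By (5.1), $H^{n+1}_s(\mathcal J)$ injects into $H^{n+1}_s(Z^\sharp,\mathcal O)$. By Theorem 4.4, it injects into $H^{n+1}_s(Y,\mathcal O)$.

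Let $\mathcal F\subset\pi_*\mathcal O_Y$ be a coherent subsheaf containing $1$. The map $\mathcal J\to\pi_*\mathcal O_Y$ factors through $\mathcal J\otimes\mathcal F$ by multiplication. So $H^{n+1}_s(\mathcal J)\to H^{n+1}_s(\mathcal J\otimes\mathcal F)$ is injective. By (5.2), evaluation at $1$,
$$\operatorname{Hom}_X(\mathcal F,\mathcal O_X)\to H^0(X,\mathcal O_X),$$
is surjective after completion at every $s$. Hence it is surjective, and $\mathcal O_X\to\mathcal F$ splits.

Since $\pi_*\mathcal O_Y$ is the filtered union of these $\mathcal F$, the map $\mathcal O_X\to\pi_*\mathcal O_Y$ is ind-split. The last assertion follows by localization. ∎

### Proof of Theorem B

(1) Cover $\operatorname{Spec}R_{\mathbb Q}$ by finitely many irreducible principal opens on which $K+\Delta\sim_{\mathbb Q}0$. They spread out to a cover of $\operatorname{Spec}R[1/N]$. Apply Theorem A to each, with $X=S$.

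For $\mathfrak p$ of large residue characteristic $p$, we obtain a pure map $R_{\mathfrak p}\to B$ such that the $p$-adic completion $\widehat B$ is perfectoid. Purity is tested by tensoring with the injective hull of the residue field, which is $p$-power torsion. So $R_{\mathfrak p}\to\widehat B$ is pure.

(2) Suppose $R_{\mathbb Q}$ is Du Bois. Apply Theorem 4.4 with $Z^\sharp=Z=S=\operatorname{Spec}R$, and invert $N$. We obtain an integral $R$-algebra $B$ with everywhere perfectoid spectrum, such that $H^i_{\mathfrak m}(R)\to H^i_{\mathfrak m}(B)$ is injective for all maximal ideals $\mathfrak m$ and all $i$.

For each finite $R$-subalgebra $R'\subset B$, local duality shows that $\operatorname{Ext}^j_R(R',\omega_R^\bullet)\to\operatorname{Ext}^j_R(R,\omega_R^\bullet)$ is onto for all $j$. Localize at $\mathfrak p$, dualize, and take the union over $R'$. We find that $R_{\mathfrak p}\to B_{\mathfrak p}$ is injective on local cohomology at $\mathfrak p$. When $p\in\mathfrak p$, passing to the $p$-adic completion of $B_{\mathfrak p}$ does not change this local cohomology. So $R_{\mathfrak p}$ is perfectoid injective.

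Finally, every point of $\operatorname{Spec}R_{\mathbb Q}$ specializes to points of arbitrarily large residue characteristic. Normality and the $\mathbb Q$-Gorenstein property spread out. The converses in (1) and (2) therefore follow from [BMP2, Theorem C]. ∎

## 6. Proof of Theorem C

We need one more topological fact. The use of perverse sheaves to control all finite covers at once comes from [Bh].

**Lemma 6.1.** *Let $U$ be smooth, affine and of pure dimension $n$ over $\mathbb C$, and let $g\colon U'\to U$ be finite and surjective. Then $H^n_c(U,\mathbb Z/p^m)\to H^n_c(U',\mathbb Z/p^m)$ is injective.*

*Proof.* Put $A=\mathbb Z/p^m$. The complex $g_*A[n]$ lies in perverse degrees $\le0$, so it maps to its zeroth perverse cohomology sheaf $\mathcal P$.

The composite $A_U[n]\to\mathcal P$ is injective on a dense open set. Since $U$ is smooth, $A_U[n]$ is perverse and has no nonzero perverse subsheaf with nowhere dense support. So the composite is injective. Let $\mathcal Q$ be its perverse cokernel.

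Artin vanishing gives $H^{-1}_c(U,\mathcal Q)=0$ [BBD, §4.1]. Hence $H^n_c(U,A)\to H^0_c(U,\mathcal P)$ is injective. This map factors through $H^n_c(U',A)$. ∎

### Reductions

Choose a faithfully flat map $V\to W(k')$ with $k'$ algebraically closed. The ring $W(k')$ is the filtered union of the rings $W(k)$, for $k\subset k'$ countable and algebraically closed. So any finitely presented data descend to some such $W(k)$.

It suffices to prove the theorem over these rings. For (2), splitting of a given finite cover can be checked after faithfully flat base change.

For (1), we construct below an everywhere perfectoid cover over $W(k)$. Its base change $Y$ to $W(k')$ has perfectoid $p$-adic completion, because $k$ and $k'$ are perfect. A coherent $\mathcal O_X$-submodule of $\pi_*\mathcal O_Y$ containing $1$ then has a map to $\mathcal O_X\otimes_VW(k')$ that fixes $1$. The image lies in $\mathcal O_X\otimes_VV'$ for a finite free $V$-submodule $V'\subset W(k')$ containing $1$. Since $1\notin pV'$, the inclusion $V\to V'$ splits. This gives ind-splitting over $V$.

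So assume $V=W$ as in §3, and that $X$ is connected. Then $H^n(X,\omega_X/p^m)\cong W/p^m$. Let $\eta_m$ generate its socle; it comes from $H^n(X,\omega_X/p)$. Apply the duality (5.2) over $W$, using $H^{n+1}_{(p)}(X,-)=\varinjlim_mH^n(X,-/p^m)$. We get the following criterion.

**(6.1)** *A map $\mathcal O_X\to\mathcal F$ of coherent sheaves splits if, for every $m$, the image of $\eta_m$ in $H^n(X,\omega_X\otimes\mathcal F/p^m)$ is nonzero.*

### Trivial canonical bundle

Identify $\omega_X$ with $\mathcal O_X$. Embed $X$ in $\mathbb P^r_W$ so that $D=X\cap\{x_0=0\}$ is a smooth divisor. Take $Y=\varprojlim X'$ from Proposition 2.2(i), with $\Lambda=W\subset\mathbb C$.

A class in $H^n(X_C,\mathbb Z/p^m)$ that vanishes on $X'_C$ lies in the Gysin image of $D_C$. By the weak Lefschetz theorem, this image is $hH^{n-2}(X_C,\mathbb Z/p^m)$. By Proposition 3.3, $\operatorname{per}(\eta_m)$ does not vanish on $X'$. Hence $\eta_m$ does not vanish on $X'$ either.

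By (6.1), $\mathcal O_X\to\mathcal O_{X'}$ splits for every $X'$. This proves (1).

### Fano schemes

Put $L=\omega_X^{-1}$. Choose $e\ge2$ prime to $p$ with $L^e$ very ample, and a divisor in $|L^e|$ smooth over $W$. Let $c\colon Z\to X$ be the associated cyclic cover, and $D\subset Z$ its reduced ramification divisor. Then $Z$ is smooth and connected, $\mathcal O_Z(-D)=c^*\omega_X$, and $U=(Z\setminus D)_C$ is affine. The composite
$$\omega_X\to c_*\mathcal O_Z(-D)\to c_*\mathcal O_Z=\textstyle\bigoplus_{j=0}^{e-1}L^{-j}$$
is the inclusion of a direct summand.

By Proposition 3.3, the image of $\eta_m$ in $H^n(Z,\mathcal O/p^m)$ has nonzero period. So its image in the relative group $H^n(Z,\mathcal O(-D)/p^m)$ has nonzero period in $H^n_c(U,\mathbb Z/p^m)^\natural$.

Let $Z'\to Z$ be a finite surjection with $Z'$ integral, and let $D'$ be the pullback of $D$. By Lemma 6.1, the period of $\eta_m$ stays nonzero for the pair $(Z',D')$. Hence $\eta_m$ is nonzero in
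$$H^n(Z',\mathcal O(-D')/p^m)=H^n(X,\omega_X\otimes\mathcal O_{Z'}/p^m).$$
By (6.1), $\mathcal O_X\to\mathcal O_{Z'}$ splits. Every finite cover of $X$ receives an $X$-morphism from such a $Z'$. This proves (2).

### Optimality

Let $n\ge p$, and let $X$ be the $n$-th power of an elliptic curve over $W$ with supersingular reduction. The first $p$ factors give classes $\alpha_1,\dots,\alpha_p\in H^1(X_k,\mathcal O)$ that are killed by Frobenius and have nonzero product.

Let $Y\to X$ be affine with perfectoid $p$-adic completion. By [BMS, Lemmas 3.9 and 3.10], Frobenius on $\mathcal O_{Y_k}$ is surjective, and its kernel $\mathcal I$ satisfies $\mathcal I^p=0$. So the pullback of each $\alpha_j$ comes from $H^1(Y_k,\mathcal I)$, and the product $\alpha_1\cdots\alpha_p$ vanishes on $Y_k$.

Ind-splitting would force $H^p(X_k,\mathcal O)\to H^p(Y_k,\mathcal O)$ to be injective. Thus $X$ is not perfectoid split. ∎

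## 7. Proof of Theorem D

Put $c=\operatorname{lct}_0(f)\in\mathbb Q_{>0}$ and $R=\mathbb Z[x]_{(p,x)}$. Fix compatible rational powers of $f$. The pair $(R,t\operatorname{div}f)$ is *$+$-regular* if $1\mapsto f^t$ splits in every finite normal domain extension containing $f^t$.

This condition is unchanged by completion, and it implies that the pair is klt [BMP1, §6]. So the threshold is at most $c$. We must prove $+$-regularity for all rational $0\le t<c$, with a bound on $p$ independent of $t$.

**Construction.** Work first over $\mathbb Q$. Let $P=\mathbb P^n$, and let $A_0\subset P$ be the complement of $\{f\neq0\}\subset\mathbb A^n$. Let $Z$ be the normalization of $P$ in $\mathbb Q(x)(f^c)$; it is étale outside $A_0$. Choose a projective resolution $X_0\to Z$ that is an isomorphism outside $A_0$, such that the reduced preimage $F$ of $A_0$ has simple normal crossings. Write $\rho\colon X_0\to P$ and $G=R\rho_*\mathcal O(-F)$.

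Near the origin, $(P,c\operatorname{div}f)$ is log canonical. As in §5, the form $\theta=f^{-c}dx_1\wedge\dots\wedge dx_n$ is a section of $\omega_{X_0}(F)$ over a neighbourhood of the origin. There the composite
$$\mathcal O_P\xrightarrow{\ f^c\ }G\xrightarrow{\ \theta\ }\rho_*\omega_{X_0}\xrightarrow{\ \operatorname{tr}\ }\omega_P$$
is an isomorphism. Spread out, so that the first map is split injective near the zero section over $\mathbb Z[1/N]$.

Take $L$ from Lemma 4.3, and a general $A\in|L|$. After enlarging $N$, the divisor $A$ misses the zero section, $F'=F+\rho^*A$ has relative simple normal crossings, and all primes $p\nmid N$ satisfy $p\ge n+2$.

Let $\mathcal I\subset\mathcal O_Z$ be the ideal of the reduced preimage of $A_0\cup A$. Let $U\subset Z_{\mathbb C}$ be the complement of this preimage. It is smooth and affine.

**A class with nonzero period.** Fix $p\nmid N$ and $m$. Let $s\in P(k)$ be the origin, and let $\xi$ generate the socle of $H^n_s(P_W,\mathcal O/p^m)$. Forgetting supports, $f^c\xi$ gives a class $\eta\in H^n(Z_W,\mathcal I/p^m)$.

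By the splitting above and Lemma 4.3, $\eta$ is nonzero in $H^n(X_{0,W},\mathcal O(-F')/p^m)$. This group is the cohomology of $X_0$ relative to the semi-simplicial scheme of strata of $F'$, all of which are smooth and proper. By Proposition 3.2, $\operatorname{per}(\eta)$ is nonzero in $H^n_c(U,\mathbb Z/p^m)^\natural$.

**Finite covers.** Let $0\le t<c$ be rational. Let $Z'$ be the normalization of $Z$ in any finite extension of its function field that contains $f^t$, and put $\mathcal I'=\sqrt{\mathcal I\mathcal O_{Z'}}$. By Lemma 6.1, $\eta$ remains nonzero in $H^n(Z'_W,\mathcal I'/p^m)$. Hence $f^c\xi\ne0$ in $H^n_s(Z'_W,\mathcal I'/p^m)$.

Near $s$, multiplication by $f^c$ factors as
$$\mathcal O_P\xrightarrow{\ f^t\ }\mathcal O_{Z'}\xrightarrow{\ f^{c-t}\ }\mathcal I'.$$
So $f^t\xi\neq0$ in $H^n_s(Z'_W,\mathcal O/p^m)$. Taking the colimit over $m$, we see that $f^t\colon H^{n+1}_s(P_W,\mathcal O)\to H^{n+1}_s(Z'_W,\mathcal O)$ is injective.

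Since $R$ is regular, local duality and faithful flatness show that $f^t\colon\mathcal O_P\to\mathcal O_{Z'}$ splits over $R$. The integer $N$ depends on neither $t$ nor $Z'$, so the theorem follows. ∎
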